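\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=3cm,vmargin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\g{\gamma}
\def\d{\delta}
\def\e{\varepsilon}
\def\Om{\Omega}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\D{\mathbb{D}}
\def\En{\mathcal{E}}
\def\w{\mathsf{w}}
\def\SLE{\mathrm{SLE}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\crad}{crad}

\title{Natural parametrization of SLE$_4$:\\ convergence of the discrete free field contour line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the zero contour line of the discrete Gaussian free field on the triangular lattice, run at a constant number of steps per unit of time, converges to SLE$_4$ in its natural parametrization. Schramm and Sheffield \cite{SS09,SS13} obtained this convergence up to time change. The speed is deterministic, does not depend on the domain, and is regularly varying of index $-3/2$ in the mesh. In particular, the discrete contour line has growth exponent $3/2$ and two-arm exponent $1/2$.
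\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A discrete interface comes with an obvious clock, its number of steps. This clock is lost in the theorems that identify the scaling limit of an interface as an SLE$_\kappa$, since they deal with curves up to time change. The natural parametrization of SLE was introduced in \cite{LS} as its candidate limit, and is now known to be a Minkowski content \cite{LR}. It can also be built from the Gaussian free field, as was shown by Benoist \cite{Ben} for $\kappa<4$ and by Margarint and Schoug \cite{MS} for $\kappa=4$. Convergence of the number of steps has been proved for loop-erased random walk \cite{LV}, for critical percolation \cite{GPS,HLS} and, in a recent preprint, for FK interfaces with $1\leq q<4$ \cite{OAI}.

In this paper, we prove this convergence for the free field itself (Theorem \ref{thm:main}). On a lattice of mesh $\d$, the Schramm--Sheffield contour line run at $N(\d)$ steps per unit of time converges uniformly to naturally parametrized SLE$_4$, jointly with the field and with its total duration. The function $N$ is the same in all domains, and is the product of $\d^{-3/2}$ and a slowly varying factor. The exponent $3/2$ is the one predicted in the physics literature \cite{KH}. To our knowledge, even this exponent had not been established for the discrete curve. As in \cite{GPS,HLS}, the normalization is defined from the lattice model, and we do not prove that the slowly varying factor converges.

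The Markovian characterization of \cite{LS,Ben} cannot be applied directly, because a limit of counting measures has no a priori reason to be conformally covariant. Our proof has two main steps. We first compare, at different scales, the probability that the contour through an edge is long. Such estimates usually require a separation lemma for arms. We replace it by a deterministic fact: every long curve through a point has a long subarc through this point whose two sides are both well visible from infinity. We then show that the expected length of the contour line in a small ball only depends on the shape of the domain seen from this ball. As SLE$_4$ approaches a point, this shape forgets the initial domain, which forces the expected length to be given by the Green's function of SLE$_4$. No rate of convergence to SLE is needed.

Several ingredients come from earlier work. Lemmas \ref{lem:mean} and \ref{lem:dec} are versions of the expectation bounds and of the near independence lemma of \cite{SS09}, for which we give short proofs. Lemma \ref{lem:hook} plays the role of the barriers theorem of that paper, and we derive it from the isomorphism of \cite{Lup,ALS}. Normalizing by an arm probability and proving a ratio limit is the strategy of \cite{GPS}. Lemma \ref{lem:shape} is close to the one-point analysis of \cite{LR}. The passage from expected lengths to lengths by a Doob--Meyer argument follows an idea of \cite{LS,LV}.

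Section \ref{sec:b} contains background and the statement of the theorem. In Section \ref{sec:cond}, we study the field conditioned on pieces of contours, and in Section \ref{sec:arm} we estimate the two-arm probability. The expected length is computed in Section \ref{sec:exp} (Proposition \ref{prop:exp}), and the theorem is proved in Section \ref{sec:conv}. Section \ref{sec:other} mentions what remains open.

\section{Background}\label{sec:b}

\subsection{SLE$_4$ and its natural parametrization}

Let $\Om$ be a simply connected domain with two marked prime ends $a\neq b$, and let $\eta$ be an $\SLE_4$ from $a$ to $b$. It is a simple curve, which meets the boundary only at its ends. We call \emph{positive} the boundary arc on its right, and \emph{negative} the other one. Let $\omega_\Om(z)$ be the harmonic measure of the positive arc seen from $z$, and $\crad_\Om(z)$ the conformal radius. The Green's function of $\SLE_4$ is
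$$G_\Om(z)=\crad_\Om(z)^{-1/2}\sin(\pi\omega_\Om(z)).$$
We write $\Om_\tau$ for the domain $\Om\setminus\eta[0,\tau]$, marked at $\eta(\tau)$ and $b$.

\begin{prop}[{\cite[Theorem 1.1]{LR}}]\label{prop:LR}
The $3/2$-dimensional Minkowski content of $\eta$ defines a measure without atoms which charges every subarc. A universal multiple $\mu$ of this measure has the following property. For $\varphi\in C_c(\Om)$, the variable $\mu(\varphi)$ is in $L^2$, and for any stopping time $\tau$, the part of $\mu(\varphi)$ carried by the curve after $\tau$ has conditional expectation $\int\varphi\, G_{\Om_\tau}$ given $\eta[0,\tau]$.
\end{prop}

This is stated in \cite{LR} in the half-plane and for fixed times; conformal covariance and the strong Markov property give the above form. The \emph{natural parametrization} of $\eta$ is its parametrization by $\mu$-mass.

We will also look at $\eta$ from a point $z\in\Om$. Parametrize it so that $\crad_{\Om_t}(z)=e^{-t}\crad_\Om(z)$, and let $f_t:\D\to\Om_t$ be conformal with $f_t(0)=z$ and $f_t'(0)>0$. Let $e^{iW_t}$ and $e^{iV_t}$ be the preimages of $\eta(t)$ and $b$, with $\Theta_t=(W_t-V_t)/2\in(0,\pi)$. Then $W$ is the radial driving function, and by \cite{SW},
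\begin{equation}\label{eq:radial}
\Theta\text{ is a standard Brownian motion},\qquad dV_t=-\cot\Theta_t\,dt.
\end{equation}
The curve ends when $\Theta$ leaves $(0,\pi)$. Note that $\Theta_t/\pi$ is the harmonic measure of one of the two arcs of $\Om_t$.

\subsection{The Gaussian free field and its contour line}

We normalize the free field to have covariance $-\log|z-w|+O(1)$, and set $\lambda=\pi/2$. Let $h$ be the free field in $\Om$ with boundary values $\lambda$ and $-\lambda$ on the positive and negative arcs. By \cite{SS13}, it can be coupled with $\eta$ so that, for any stopping time $\tau$, the conditional law of $h$ given $\eta[0,\tau]$ is that of the free field with boundary values $\pm\lambda$ in $\Om_\tau$. In this \emph{level line coupling}, $\eta$ is a measurable function of $h$.

\subsubsection{Discrete contours}

We work on the triangular lattice of mesh $\d$, and we identify edges with their midpoints. The discrete free field on a finite set of vertices, with given values outside this set, has density proportional to $e^{-\En(h)/2}$, where
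$$\En(h)=c_0\sum_{\{x,y\}\text{ edge}}(h(x)-h(y))^2,\qquad c_0=\frac1{2\pi\sqrt3}.$$
We extend it affinely to each triangle. A \emph{lattice domain} is the inside of a simple closed lattice path, marked at the midpoints $a\neq b$ of two boundary edges. It carries the discrete free field with boundary values $\pm\lambda$ on its two arcs.

Each triangle has zero or two edges whose endpoints have opposite signs. In the second case, we join these two edges through the center of the triangle, and call this path a \emph{step}. Steps form disjoint simple curves, the \emph{contours}, which we orient so that positive vertices are on the right. All contours are loops, except for the \emph{contour line} $\g$, which goes from $a$ to $b$.

A \emph{strand} is a simple oriented arc $\ell$ made of possible steps. We denote by $[\ell]$ the event that $\ell$ is part of a contour, i.e.\ that every edge it meets has a positive right endpoint and a negative left endpoint.

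\subsubsection{Regular sequences}

An \emph{explored domain} $S$ is a lattice domain together with a possible initial segment of its contour line, which may be trivial. We write $\P_S$ for the law of the field conditioned on this segment, and $\Om_S$ for the slit domain, marked at the tip and at $b$. Under $\P_S$, the letter $\g$ stands for the rest of the contour line, and $\Lambda$ for the counting measure on the edges crossed by $\g$.

Curves in $\overline\D$ are compared uniformly up to reparametrization, and fields are compared in $H^{-2}_{\rm loc}$.

\begin{defn}
A sequence $S_n$ of explored domains with meshes $\d_n\to0$ is \emph{regular}, with limit $(\Om,a,b)$, if there are conformal maps $f_n:\D\to\Om_{S_n}$ converging locally uniformly to a conformal map $f:\D\to\Om$, such that the law of $(h\circ f_n,f_n^{-1}\circ\g)$ under $\P_{S_n}$ converges to the level line coupling in $(\D,f^{-1}(a),f^{-1}(b))$.
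\end{defn}

One may normalize the maps $f_n$ at any point of $\Om$. The following is our only input on the convergence of $\g$.

\begin{thm}[{\cite{SS09}, \cite[Theorems 1.2 and 1.3]{SS13}}]\label{thm:SS}
Consider lattice domains with meshes tending to $0$, whose uniformizing maps converge locally uniformly to a conformal map. If the preimages of their marked points converge to two distinct points, then they form a regular sequence.
\end{thm}

In \cite{SS13}, the discrete fields are realized as projections of one continuum field, and their contour lines converge in probability. The projections also converge, because discrete Green's functions do. This gives the joint convergence.

\subsection{Convergence in the natural parametrization}

Let $(D,a,b)$ be a bounded Jordan domain. Let $D_\d$ be lattice domains of mesh $\d$ whose two arcs converge to those of $D$, uniformly up to reparametrization. We assume that for some $\beta>1/2$ and $C<\infty$,
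\begin{equation}\label{eq:bdry}
\mathrm{Area}\{z\in D_\d:\dist(z,\partial D_\d)\leq t\}\leq Ct^\beta\qquad\text{for all $\d$ and all }t\geq\d.
\end{equation}
This holds for example if the perimeters are bounded. It is only used to rule out an accumulation of length near the boundary.

\begin{thm}\label{thm:main}
There is a deterministic function $N(\d)$, which satisfies $N(t\d)/N(\d)\to t^{-3/2}$ as $\d\to0$ for every $t>0$, such that the following holds for all $D$ and $D_\d$ as above.

Let $h_\d$ be the discrete field in $D_\d$, let $|\g_\d|$ be the number of steps of its contour line, and let $\hat\g_\d(t)$ be the position of this line after $N(\d)t$ steps. Let $(h,\eta)$ be the level line coupling in $D$, and let $\hat\eta$ be the curve $\eta$ in its natural parametrization. Both curves are kept constant after their end. Then, as $\d\to0$,
$$\left(h_\d,\ \hat\g_\d,\ \frac{|\g_\d|}{N(\d)}\right)\longrightarrow\big(h,\ \hat\eta,\ \mu(D)\big)$$
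in law, where curves are compared in the uniform norm on $[0,\infty)$. Moreover,
$$\frac{\E|\g_\d|}{N(\d)}\longrightarrow\int_DG_D\in(0,\infty).$$
\end{thm}

\subsection{Classical estimates}

The letters $c,C$ denote positive constants, which may depend on the parameters written as subscripts.

\subsubsection{Potential theory}

We use freely the Koebe, Harnack and Beurling estimates, the invariance principle, and the gradient and mean value bounds for discrete harmonic functions \cite{Law,LL}. Let us record two consequences of the Beurling estimate.

First, on the lattice of mesh $1$, let $\mathsf g$ be the Green's function of simple random walk killed on a set that contains a path from $B(x,Lr)$ to infinity. Then
\begin{equation}\label{eq:green}
\mathsf g(x,y)\leq C_L\Big(1+\log^+\frac r{1+|x-y|}\Big).
\end{equation}

Second, uniformizing maps are equicontinuous along connected sets. If $\psi:U\to\D$ is conformal and $r=|(\psi^{-1})'(0)|$, then
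\begin{equation}\label{eq:equi}
K\subset U\text{ connected},\ \ \mathrm{diam}\,K\leq tr\quad\Longrightarrow\quad\mathrm{diam}\,\psi(K)\leq o(1)\ \text{ as }t\to0,
\end{equation}
uniformly in $U$ and $K$. Indeed, Brownian motion started away from $K$ is unlikely to hit $K$ before leaving $U$. For the same reason, \eqref{eq:equi} holds for the map onto a round annulus $\{1<|w|<m\}$ of a bounded doubly connected domain $U\supset\{r<|z|<4r\}$ whose inner boundary lies in $B(0,r)$ and has diameter at least $r/100$, and whose outer boundary comes within $Lr$ of $0$. In this case $4\leq m\leq C_L$, and the bound depends only on $L$.

We also note that if $\chi$ has finite support and $u$ is discrete harmonic wherever $\chi u\neq0$, summation by parts gives
\begin{equation}\label{eq:cacc}
\En(\chi u)=c_0\sum_{\{x,y\}}(\chi(x)-\chi(y))^2u(x)u(y).
\end{equation}

\subsubsection{Gaussians}

Suppose that a Gaussian vector is conditioned to lie in a convex set, and let $X$ be a linear form whose variance before conditioning is $v$. The Brascamp--Lieb inequality \cite{BL}, applied to the exponential tilts of the conditioned law, gives
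\begin{equation}\label{eq:BL}
\mathrm{Var}\,X\leq v,\qquad \E\,e^{X-\E X}\leq e^{v/2}.
\end{equation}
If $h$ is a discrete free field and $f$ has zero boundary values, the law of $h+f$ has density $\exp(\En(h,f)-\En(f)/2)$ with respect to that of $h$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CM}
\P(h+f\in A)\geq e^{-\En(f)}\,\P(h\in A)^2.
\end{equation}

\subsubsection{Excursions}

An \emph{excursion} in a finite set of vertices $U$ is a lattice path $\xi=(x_0,\dots,x_k)$, $k\geq2$, whose vertices are in $U$ except for its two ends, which are not. Its weight is $\w(\xi)=6^{-k}$. By \cite[Proposition 2.4]{ALS}, which extends \cite{Lup}, the free field in $U$ with nonnegative boundary values $\phi$ can be coupled with a Poisson process of excursions of intensity $c\,\phi(x_0)\phi(x_k)\w(\xi)$, in such a way that the field is positive along each of them. Hence, for any family $\Gamma$ of excursions,
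\begin{equation}\label{eq:iso}
\P(\text{the field is positive along no }\xi\in\Gamma)\leq\exp\Big(-c\sum_{\xi\in\Gamma}\phi(x_0)\phi(x_k)\w(\xi)\Big).
\end{equation}

Weights will be bounded from below as follows. Let $K\subset U$ be a ball of radius $\rho\geq10$ (in mesh $1$), and suppose that a path outside $U$ goes to infinity from within distance $L\rho$ of $K$. Let $\Gamma_1,\Gamma_2$ be two events for the walk stopped when it leaves $U$, each of probability at least $q$ from every vertex of $K$. Let $\Gamma$ consist of the excursions made of a reversed path of $\Gamma_1$ and a path of $\Gamma_2$ started from the same vertex of $K$. Then
\begin{equation}\label{eq:weight}
\w(\Gamma)\geq c_Lq^4.
\end{equation}
Indeed, if $n(\xi)$ counts visits to $K$, then $\sum_\Gamma n\w\geq q^2|K|$, while $\sum_\Gamma n^2\w\leq2\sum_{x,y\in K}\mathsf g(x,y)\leq C_L|K|^2$ by \eqref{eq:green}. The Cauchy--Schwarz inequality concludes.

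\section{The field conditioned on contours}\label{sec:cond}

We show here that conditioning on strands, however unlikely they are, has a bounded effect on the field. The mesh is $1$ throughout this section.

\begin{defn}
A \emph{conditioned field} is a discrete free field on a finite set, with boundary values in $[-\lambda,\lambda]$, conditioned on an event of positive probability of the following form: for each edge in a given collection, a given endpoint is positive and the other one is negative. These endpoints and the vertices outside the finite set are \emph{pinned}. The other vertices are \emph{free}.
\end{defn}

The laws $\P_S$ and $\P_S(\,\cdot\mid[\ell])$ are examples. Given its values at pinned vertices, a conditioned field is an ordinary free field on the free vertices.

\subsection{Values along contours}

\begin{lem}\label{lem:mean}
There is a universal $C$ such that any conditioned field satisfies:
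\begin{enumerate}
\item[(i)] $|\E h(x)|\leq C$ for all $x$;
\item[(ii)] $\E\exp(h(x)^2/C)\leq2$ for pinned $x$;
\item[(iii)] $\P(|h(x)|\leq t)\leq Ct$ for pinned $x$ in the finite set.
\end{enumerate}
\end{lem}

\begin{proof}
Let $m=\max|\E h|$. Consider a vertex $x$ of the finite set which is conditioned to be positive; the negative case is symmetric. It has a neighbor $y$ with $h(y)<0$, so that
\begin{equation}\label{eq:grad}
0<h(x)<h(x)-h(y).
\end{equation}
Let $\bar h$ be the average of $h$ over the six neighbors of $x$, and let $Y=h(x)-\bar h$. By \eqref{eq:BL}, the variables $Y$ and $h(x)-h(y)$ have bounded variances. In particular $\|h(x)\|_2\leq2m+C$. Given the other values, $h(x)$ is a Gaussian of mean $\bar h$ and variance $\sigma^2=1/(6c_0)$, conditioned to be positive. Integration by parts on $(0,\infty)$ gives $\E[h(x)Y]=\sigma^2$. Hence
$$\E h(x)\,\E Y=\sigma^2-\E[h(x)(Y-\E Y)]\leq C(1+m).$$
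The function $\E h$ is harmonic at free vertices. If $m>\lambda$, we may therefore choose $x$ as above with $\E h(x)=m$. As $\E h(y)<0$, we then have $\E Y\geq m/6$, so that $m^2\leq C(1+m)$. This proves (i).

Claim (ii) follows from (i), \eqref{eq:grad} and \eqref{eq:BL}. Finally, the conditional density of $h(x)$ is at most $C(1+|\bar h|)$, and $\E|\bar h|\leq\E h(x)+\E|Y|\leq C$. This gives (iii).
\end{proof}

\begin{lem}\label{lem:pos}
Consider a conditioned field $h$ with boundary values $\pm\lambda$, and a set $U$ of free vertices all of whose pinned neighbors are positive. Given the pinned values, let $h'$ be the free field in $U$ with boundary values $h$ at pinned vertices and $0$ elsewhere. Let $\Gamma$ be a deterministic family of excursions in $U$ with pinned ends, and let $t>0$. Then, with probability at least $1-Ct$, the pinned values are such that
$$\P(h'\text{ is positive along no }\xi\in\Gamma\mid\text{pinned values})\leq e^{-ct^2\w(\Gamma)}.$$
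\end{lem}

\begin{proof}
By Lemma \ref{lem:mean}(iii) and Markov's inequality, with probability at least $1-Ct$, the excursions with $h\geq t$ at both ends carry at least half of the weight of $\Gamma$. We then apply \eqref{eq:iso}.
\end{proof}

\subsection{Decoupling}

Let $r\geq100$. Suppose that the vertices of $B=B(z,2r)$ are free, and that a pinned path joins $B(z,Lr)$ to infinity. We can write $h=h^0+u$, where $h^0$ is the free field in $B$ with zero boundary values, and $u$ is independent of $h^0$ and harmonic in $B$. Let $\P^0$ be the law of $h^0$, and let $\|u\|$ be the maximum of $|u|$ on $B(z,3r/2)$.

\begin{lem}\label{lem:dec}
We have $\E\exp(\|u\|^2/C_L)\leq2$. Moreover, for any strand $\ell\subset B(z,r+2)$,
$$c_L\,\P^0[\ell]\leq\P[\ell]\leq C_L\,\P^0[\ell].$$
If two such balls are at distance more than $1$, and $\ell,\ell'$ are strands as above in each of them, then $\P([\ell]\cap[\ell'])\leq C_L\,\P^0[\ell]\,\P^0[\ell']$.
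\end{lem}

\begin{proof}
Let $x\in B(z,7r/4)$. Then $u(x)$ is the sum of a convex combination of pinned values and an independent centered Gaussian. The variance of this Gaussian is a constant times an average of $\mathsf g(y,x)$ over $y\in\partial B$, where the walk is killed on the pinned set. By Lemma \ref{lem:mean}(ii), Jensen's inequality and \eqref{eq:green}, we get $\E\exp(u(x)^2/C_L)\leq2$. As $\|u\|$ is at most a constant times the average of $|u|$ over $B(z,7r/4)$, the first claim follows.

Let $\chi$ be a smooth cutoff at scale $r$, equal to $1$ on $B(z,1.2r)$ and supported in $B(z,1.4r)$. Fix $u$, and let $X=\En(h^0,\chi u)$. The gradient estimate gives $\sum_x|\Delta(\chi u)(x)|\leq C\|u\|$ and $\En(\chi u)\leq C\|u\|^2$. We may assume $\P^0[\ell]>0$, and then
$$\frac{\P([\ell]\mid u)}{\P^0[\ell]}=\E^0\big[e^{X-\En(\chi u)/2}\,\big|\,[\ell]\big].$$
Summation by parts and Lemma \ref{lem:mean}(i), applied to $\P^0(\,\cdot\mid[\ell])$, give $|\E^0[X\mid[\ell]]|\leq C\|u\|$. By Jensen's inequality and \eqref{eq:BL}, the above ratio lies between $e^{-C\|u\|-C\|u\|^2}$ and $e^{C\|u\|}$. It remains to average over $u$. For two balls, we use conditional independence given the field outside, and the Cauchy--Schwarz inequality.
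\end{proof}

\section{The two-arm probability}\label{sec:arm}

We now compare the probability that an edge is on the contour line with the probability that it is on any long contour. The key point is Lemma \ref{lem:bal}, which finds in any long contour a strand that can be attached to the boundary at a bounded cost.

\subsection{Comparison across scales}

\begin{defn}
In mesh $1$, let $e$ be an edge and $r\geq100$. We denote by $p(r)$ the probability, for the field with zero boundary values in $B(e,2r)$, that a contour goes through $e$ and leaves $B(e,r)$. We set $p(r)=1$ for $r<100$, and
$$M(\d)=\d^{-2}p(1/\d).$$
\end{defn}

By symmetry, $p(r)$ does not depend on $e$. It is bounded away from $0$ on bounded intervals.

\begin{prop}\label{prop:edge}
Let $S$ be an explored domain of mesh $1$, and $e$ an edge in $\Om_S$ such that $4r\leq\dist(e,\partial\Om_S)\leq Lr$. Then $\P_S(e\in\g)\leq C_L\,p(r)$. If moreover $\omega_{\Om_S}(e)\in[1/4,3/4]$ and $r\geq C_L$, then $\P_S(e\in\g)\geq c_L\,p(r)$.
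\end{prop}

\begin{proof}
By following the contour forward from $e$ until it leaves $B(e,r)$, we write the event defining $p(r)$ as a disjoint union of events $[\ell]$. Lemma \ref{lem:dec} gives the upper bound.

We will see in Lemma \ref{lem:bal} that on this event, one of four fixed ways of revealing the contour from $e$ produces at some step a strand of a special kind, called balanced. One of the four does so with $\P^0$-probability at least $p(r)/4$. Stopping it at the first such step, we get disjoint events $[\ell]$, with $\ell$ balanced and $\sum\P^0[\ell]\geq p(r)/4$. Lemma \ref{lem:hook} will show that $\P_S(e\in\g\mid[\ell])\geq c_L$ for each of them. We conclude by Lemma \ref{lem:dec}.
\end{proof}

Our reference domain is the regular hexagon $H$ with corners $e^{ik\pi/3}$, marked at $\pm1$. Let $H_\d$ be the lattice hexagon $\d\lfloor1/\d\rfloor H$, marked at two opposite boundary edges next to these corners.

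\begin{prop}\label{prop:scales}
If $1/L\leq r/r'\leq L$, then $p(r)\leq C_L\,p(r')$. Moreover, for $\e\in(0,1)$ and $\alpha>1/2$,
\begin{align}
\limsup_{R\to\infty}\ p(\e R)/p(R)&\leq C\e^{-1/2},\label{eq:sharp}\\
p(r)&\leq C_\alpha(R/r)^\alpha p(R)\qquad\text{for }1\leq r\leq R.\label{eq:potter}
\end{align}
\end{prop}

\begin{proof}
For the first claim, apply Proposition \ref{prop:edge} with both $r$ and $r'$ to a central edge of a hexagon of side about $10\max(r,r')$.

It is now enough to prove \eqref{eq:sharp} for small $\e$. Let $e$ be an edge at the origin in $RH_{1/R}$, and stop the contour line when the conformal radius seen from $e$ is first at most $100\e R$. Consider the event that this happens, and that the harmonic measure of the positive arc is then in $(1/4,3/4)$. By Theorem \ref{thm:SS} and \eqref{eq:radial}, its probability tends to the probability that $\Theta$ survives up to time $t=\log(\crad_H(0)/100\e)$ and that $\Theta_t\in(\pi/4,3\pi/4)$. This is at least $c\e^{1/2}$. We apply the upper bound of Proposition \ref{prop:edge} at time $0$, and its lower bound, with $L=100$, at the stopping time. For large $R$, we get
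$$Cp(R)\geq\P(e\in\g)\geq c\,\e^{1/2}p(\e R).$$

Finally, fix $\e$ so small that $p(\e R)\leq\e^{-\alpha}p(R)$ for all large $R$. Iterating this inequality and using the first claim gives \eqref{eq:potter}.
\end{proof}

\begin{prop}\label{prop:mom}
Let $S_n$ be regular with limit $\Om$, let $K\subset\Om$ be compact, and set $\nu_n=\Lambda/M(\d_n)$. For large $n$, all edges $e\in K$ and all $\rho>0$, we have under $\P_{S_n}$:
\begin{gather}
\P(e\in\g)\leq C_K\,\d_n^2M(\d_n),\label{eq:one}\\
\E\big[\nu_n\otimes\nu_n\{(z,w)\in K^2:|z-w|\leq\rho\}\big]\leq C_K(\rho+\d_n)^{1/2}.\label{eq:two}
\end{gather}
In particular, $\nu_n(K)$ is bounded in $L^2$.
\end{prop}

\begin{proof}
The bound \eqref{eq:one} follows from the two previous propositions. Let $e,e'\in K$ be at distance $s$, with $s/\d_n$ large. Stop $\g$ when it first comes within $10s$ of $e$, possibly at time $0$. At that time, the balls of radius $c_Ks$ around $e$ and $e'$ satisfy the assumptions of Lemma \ref{lem:dec}. Using \eqref{eq:potter} with $\alpha=3/4$, we get
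$$\P(e,e'\in\g)\leq C_K\,p(s/\d_n)^2\leq C_K\,p(1/\d_n)^2(s+\d_n)^{-3/2}.$$
When $s/\d_n$ is bounded, the last expression is bounded below by \eqref{eq:potter}, so the same bound holds. Summing over $e$ and $e'$ gives \eqref{eq:two}.
\end{proof}

\subsection{Every long contour contains a balanced strand}

Let $\e_0>0$ be a small universal constant, fixed in the next proof. A strand through $e$ in $B(e,r)$ is \emph{balanced} if it has diameter at least $r/100$, and if each of its two sides has harmonic measure at least $\e_0$ seen from infinity.

\begin{lem}\label{lem:bal}
Let $r$ be large, and suppose that a contour through $e$ leaves $B(e,r)$. Consider the following four ways of revealing it step by step from $e$:
\begin{itemize}
\item forward only, or backward only, until it leaves $B(e,r/2)$;
\item forward and then backward, or backward and then forward, each time until it leaves $B(e,r/100)$.
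\end{itemize}
In at least one of them, the revealed strand is balanced at some step.
\end{lem}

\begin{proof}
Take $e$ as the origin, and let the strands grow continuously. The arcs met in the four procedures once a first end has reached an edge outside $B(0,r/100)$ form a connected family. On this family, the harmonic measure $\omega$ of the right side is continuous. By the Beurling estimate, it varies by $O(r^{-1/2})$ during one step. If the lemma fails, we may thus assume by symmetry that $\omega<2\e_0$ on the whole family. We will show that the two halves of the contour then spiral in opposite directions.

Let $\zeta$ be a simple polygonal arc started at $0$, parametrized by logarithmic capacity. Let $g_t$ map the complement of its part up to time $t$ onto $\{|w|>1\}$, with $g_t(z)\sim e^{-t}z$. Let $e^{iW_t}$ and $e^{iV_t}$ be the images of the tip and of $0$, with $W_t-V_t=2\pi\omega_t$, where $\omega_t$ is the harmonic measure of the right side. The Loewner equation gives
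\begin{equation}\label{eq:V}
\partial_tV_t=-\cot(\pi\omega_t).
\end{equation}
The function $F_t(z)=\log(e^tg_t(z)/z)$, with $F_t(\infty)=0$, is holomorphic off the arc. With a continuous choice of argument, the quantity $W_t-\arg\zeta(t)-\mathrm{Im}\,F_t(\zeta(t))$ is continuous and belongs to $2\pi\mathbb Z$, so it is constant.

We claim that $|\mathrm{Im}\,F_t(\zeta(t))|\leq C$ when $t$ is the first hitting time of a circle $\{|z|=\rho\}$. Indeed, $|F_t(2\zeta(t))|\leq C$ by Koebe distortion. On the segment from $\zeta(t)$ to $2\zeta(t)$, $\arg z$ is constant, and the point at distance $s$ from $\zeta(t)$ is at distance $s$ from the arc. At this point, the Harnack and Beurling estimates give
$$|\nabla\arg g_t|=|\nabla\log|g_t||\leq\frac2s\log|g_t|\leq\frac C{\sqrt{\rho s}}.$$
The integral over $s\in(0,\rho)$ is bounded, which proves the claim.

Let $t_1,t_2$ be the first hitting times of the radii $r/50$ and $r/2$. The capacities at these times are at most $r/50$ and at least $r/8$, so that $t_2-t_1\geq1$. By the claim and \eqref{eq:V},
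$$\arg\zeta(t_2)-\arg\zeta(t_1)=-\int_{t_1}^{t_2}\cot(\pi\omega_t)\,dt+O(1).$$
For the forward half of the contour, this winding is at most $C-\cot(2\pi\e_0)$. For the backward half, oriented away from $0$, the two sides are exchanged, and the winding is at least $\cot(2\pi\e_0)-C$.

However, up to radius $r/2$, the two halves only meet at $0$. Stop them when they first hit a given circle. Their lifts by the logarithm are disjoint crosscuts of a half-plane, which alternate in an order that does not depend on the circle. Hence the difference of their arguments at the hitting times stays in a fixed interval of length $2\pi$, and the two windings differ by at most $2\pi$. This is a contradiction if $\e_0$ is small.
\end{proof}

\subsection{Attaching a balanced strand to the boundary}

\begin{lem}\label{lem:hook}
Under the assumptions of the lower bound in Proposition \ref{prop:edge}, any balanced strand $\ell$ through $e$ with $\P_S[\ell]>0$ satisfies $\P_S(e\in\g\mid[\ell])\geq c_L$.
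\end{lem}

\begin{proof}
We work with the conditioned field $\P_S(\,\cdot\mid[\ell])$, and all constants may depend on $L$. It is enough to find a positive lattice path from the right side of $\ell$ to the positive arc of $\Om_S$, and a negative one from its left side to the negative arc. Indeed, a path of constant sign crosses no contour, so the contour through $e$ is then not a loop.

\emph{Two disjoint tubes.} The boundary of $U=\Om_S\setminus\ell$ consists of a positive and a negative arc on each component. Each of these four arcs has harmonic measure at least $c$ in $U$, seen from the circle $\partial B(e,2r)$. To check this, let $v$ be the maximum on this circle of the harmonic measure of the arc in $\Om_S$ (for an outer arc) or in the complement of $\ell$ (for an inner arc), and let $v'$ be the same maximum in $U$. We have $v\geq c$ by assumption. From the circle, Brownian motion leaves $U$ through either component with probability at least $c$, so that $v\leq v'+(1-c)v$. We conclude by the Harnack inequality.

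Let $\psi$ map $U$ onto a round annulus, as in \eqref{eq:equi}. The images of the four arcs have length at least $c$. By interpolating arguments linearly in $\log|w|$, we join the middle thirds of the two positive arcs by a strip $\Sigma_+$, and those of the two negative arcs by a strip $\Sigma_-$. We can do this so that each strip is at distance at least $c$ from the other strip and from the arcs of the other sign. Let $T_\pm$ be the set of free vertices in $\psi^{-1}(\Sigma_\pm)\cap B(e,L'r)$, where $L'$ is a large constant. Let $\Gamma_\pm$ be the family of excursions in $T_\pm$ that join a pinned vertex of sign $\pm$ along $\ell$ to a pinned vertex of sign $\pm$ along $\partial\Om_S$.

Note that a path of free vertices stays in $U$. If it then steps to a pinned vertex, it can be extended by at most half an edge so as to end on an arc of the sign of this vertex.

We claim that $\w(\Gamma_\pm)\geq c$. By Koebe distortion, the preimage of a small disk at the center of $\Sigma_+$ lies in $B(e,Cr)$ and contains a ball $K$ of radius $cr$. By conformal invariance, Brownian motion from $K$ has probability at least $c$ to reach a prescribed component of $\partial U$ while its image stays in the middle half of the strip. For $L'$ large, we can also ask that it stays in $B(e,L'r/2)$. Stop it at distance $tr$ from $\partial U$, where $t$ is a small constant. For large $r$, a random walk can be coupled to stay within $tr/2$ of this path with probability close to $1$. By the Beurling estimate, the walk then hits a pinned vertex before moving by $\sqrt t\,r$, with probability close to $1$. By \eqref{eq:equi}, it has stayed in $T_+$, and it ends on the prescribed positive arc. The claim follows from \eqref{eq:weight}, and the same argument applies to $\Gamma_-$.

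\emph{Decoupling the tubes.} Let $U_\pm$ be the set of vertices joined to $T_\pm$ by a path of free vertices of diameter at most $3\rho$, where $\rho$ is a small constant times $r$. By \eqref{eq:equi}, the sets $U_+$ and $U_-$ are disjoint and not adjacent, and all the pinned neighbors of $U_\pm$ have sign $\pm$. On $U_+\cup U_-$, write $h=h'+u$, where $u$ is harmonic, with boundary values $0$ at pinned vertices and $h$ at free vertices. Given the pinned values, the three functions $u$, $h'|_{U_+}$ and $h'|_{U_-}$ are independent, and the last two are as in Lemma \ref{lem:pos}, up to sign.

Let $d(x)$ be the distance from $x$ to $T_+\cup T_-$ in the graph of free vertices, and let $\chi=(1-d/\rho)^+$. Suppose that $d(x)\leq\rho+1$. A walk from $x$ cannot reach a free vertex outside $U_+\cup U_-$ before it hits a pinned vertex or leaves $B(x,\rho)$. Hence, by \eqref{eq:green}, the conditional variance of $u(x)$ given the pinned values is bounded. Its conditional mean is a combination of pinned values with nonnegative coefficients of sum at most $1$. So $\E u(x)^2\leq C$ by Lemma \ref{lem:mean}. There are $O(r^2)$ such vertices, and \eqref{eq:cacc} gives $\E\,\En(\chi u)\leq C$.

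Let $A$ be the set of functions that are positive along some path of $\Gamma_+$ and negative along some path of $\Gamma_-$. By Lemma \ref{lem:pos} and Markov's inequality, with probability at least $1/2$ we have both $\P(h'\in A\mid\text{pinned values})\geq c$ and $\En(\chi u)\leq C$. As $h=h'+\chi u$ on $T_+\cup T_-$, inequality \eqref{eq:CM} gives $\P(h\in A)\geq c$.
\end{proof}

\section{The expected length is given by the Green's function}\label{sec:exp}

Fix a smooth function $\theta\geq0$ of integral $1$ supported in $\D$, and let $\theta_z^\e=\e^{-2}\theta((\cdot-z)/\e)$.

\begin{defn}
For small $\d$, we define the speed $N$ from the reference hexagon:
$$N(\d)=\E_{H_\d}\big[\Lambda(\theta_0^{1/10})\big]\Big/\int\theta_0^{1/10}G_H.$$
\end{defn}

By symmetry and the Harnack inequality, $\omega_{H_\d}\in[1/4,3/4]$ on $B(0,1/10)$. Propositions \ref{prop:edge} and \ref{prop:scales} thus give
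\begin{equation}\label{eq:NM}
cM(\d)\leq N(\d)\leq CM(\d).
\end{equation}

\begin{prop}\label{prop:exp}
For any regular sequence $S_n$ with limit $\Om$, and any $\varphi\in C_c(\Om)$,
$$\frac{\E_{S_n}[\Lambda(\varphi)]}{N(\d_n)}\longrightarrow\int\varphi\,G_\Om.$$
Moreover, $N(t\d)/N(\d)\to t^{-3/2}$ as $\d\to0$, for every $t>0$.
\end{prop}

The idea is to stop the curve when it comes close to a point. The explored domain is then still regular (Lemma \ref{lem:stop}), the expected length near the point only depends on its shape (Lemma \ref{lem:same}), and this shape has a universal law (Lemma \ref{lem:shape}).

\subsection{Regularity is preserved by stopping}

Let $S_n$ be regular. We realize fields and curves $(h_n,\g_n)$ of law $\P_{S_n}$ and their limit $(h,\eta)$ on one probability space, so that the convergence is almost sure. We parametrize the curves by $[0,1]$ so that $f_n^{-1}\circ\g_n\to f^{-1}\circ\eta$ uniformly. This is only a notation: stopping times and conditionings refer to the curves up to reparametrization.

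\begin{lem}\label{lem:stop}
Let $\tau_n$ and $\tau$ be stopping times of $\g_n$ and $\eta$, with $\tau_n\to\tau$ almost surely. If $Y$ is a function of $h$ and $Y_n\to Y$ in $L^1$, then
\begin{equation}\label{eq:stop}
\E\big[Y_n\,\big|\,\g_n[0,\tau_n]\big]\longrightarrow\E\big[Y\,\big|\,\eta[0,\tau]\big]\qquad\text{in }L^1.
\end{equation}
Moreover, any subsequence has a further subsequence along which, almost surely on $\{\tau<1\}$, the domains explored up to $\tau_n$ form a regular sequence with limit $\Om_\tau$.
\end{lem}

\begin{proof}
Conditional expectations are contractions, and the variables $e^{i(h,\varphi)}$, $\varphi\in C_c^\infty(\Om)$, span a dense subspace of the integrable functions of $h$. So we may take $Y=e^{i(h,\varphi)}$ and $Y_n=e^{i(h_n,\varphi)}$. Let $Z_n$ and $Z$ be the two sides of \eqref{eq:stop}.

As the stopped curves converge, $Z$ is a limit in $L^2$ of functions of $\g_n[0,\tau_n]$. Therefore
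$$\E[Z_n\overline Z]=\E[Y_n\overline Z]+o(1)\longrightarrow\E|Z|^2.$$
On the other hand, $|Z|=e^{-v/2}$, where $v$ is the variance of the free field in $\Om_\tau$ tested against $\varphi$. Conditioning further on the pinned values at time $\tau_n$, we see that $|Z_n|\leq e^{-v_n/2}$, where $v_n$ is the corresponding discrete variance. By the convergence of discrete Green's functions, $v_n\to v$ almost surely. Hence $\limsup\E|Z_n|^2\leq\E|Z|^2$, and $Z_n\to Z$ in $L^2$.

Since $\eta$ is a function of $h$, we can apply \eqref{eq:stop} to a countable convergence determining family of bounded continuous functions of the field and the curve. Along a subsequence, the conditional laws of $(h_n,\g_n)$ thus converge almost surely to that of $(h,\eta)$, whose restriction to $\Om_\tau$ is the level line coupling. It remains to change coordinates. The uniformizing maps of the slit domains converge by Carath\'eodory's theorem. So the images of the fields converge, and the images of the remaining curves converge away from their two ends. By \eqref{eq:equi}, they converge uniformly.
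\end{proof}

\subsection{The expected length only depends on the limiting domain}

\begin{lem}\label{lem:same}
Let $S_n$ and $S_n'$ be regular sequences with the same meshes and the same limit $(\Om,a,b)$, where $\Om\supset B(0,10)$. Then
$$\E_{S_n}[\Lambda(\theta)]-\E_{S_n'}[\Lambda(\theta)]=o(M(\d_n)).$$
\end{lem}

\begin{proof}
By the $L^2$ bound of Proposition \ref{prop:mom}, it is enough to couple the two contour lines so that they coincide in $\D$ with probability tending to $1$.

Decompose the fields in $B(0,8)$ as in Lemma \ref{lem:dec}: $h_n=h_n^0+u_n$ and $h_n'=h_n'^0+u_n'$. The terms of each sum are independent, and $h_n^0$, $h_n'^0$ converge to the same Gaussian field. Dividing characteristic functions, we see that $u_n$ and $u_n'$ have the same limit in law. By Lemma \ref{lem:dec} and the gradient estimate, they are also tight for locally uniform convergence in $B(0,6)$. We can thus couple them so that $u_n-u_n'\to0$, both as distributions on $\Om$ and locally uniformly in $B(0,6)$.

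Let $\chi$ be smooth, equal to $1$ on $B(0,4)$ and supported in $B(0,5)$. By \eqref{eq:cacc}, $\En(\chi(u_n-u_n'))\to0$. Given $(u_n,u'_n)$, we can therefore couple $h_n^0$ and $h_n'^0$ so that $h_n'^0=h_n^0+\chi(u_n-u_n')$ with probability tending to $1$. In this coupling, $h_n=h_n'$ on $B(0,4)$ with high probability, and $h_n-h_n'\to0$ in probability.

Any subsequential limit $(h,\eta,h',\eta')$ has $h=h'$, and hence $\eta=\eta'$. So there are $t_n\to0$ such that, with high probability, the part of each contour line in $B(0,4)$ is within distance $t_n$ of the other line. Suppose that an edge in $\D$ is on $\g_n'$ but not on $\g_n$. The part of $\g_n'$ from this edge to its exit of $B(0,2)$ is then part of a contour of $h_n$. It is disjoint from $\g_n$, has diameter at least $1$, and stays within $t_n$ of $\g_n$. By Lemma \ref{lem:hug} below, this has probability $o(1)$. The same holds with the two lines exchanged.
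\end{proof}

\begin{lem}\label{lem:hug}
Let $S_n$ be regular with limit $\Om$, let $K\subset\Om$ be compact, and let $t_n\to0$. With probability tending to $1$, no contour other than $\g_n$ has an arc of diameter at least $1$ that lies in $K$ and within distance $t_n$ of $\g_n$.
\end{lem}

\begin{proof}
We condition on the whole curves $\g_n$, and may assume that they converge, in the coordinates of $\D$, to a fixed simple curve $\eta$ which meets the boundary only at its ends. By symmetry, we only consider arcs in the component $\Om_n^+$ on the right of $\g_n$. Along such an arc runs a negative lattice path $\xi_n$ in $\Om_n^+$.

Project the vertices of $\xi_n$ to closest points of $\eta$. As $\eta$ is injective, their parameters move by $o(1)$ at each step, and cover a range of length bounded below. So there is a finite list of pairs $0<s<s'<1$, depending only on $\eta$ and $K$, such that for large $n$ any such path passes within $o(1)$ of both $\eta(s)$ and $\eta(s')$ for one of these pairs. Fix a pair, and an integer $k$.

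Choose $k$ disjoint closed disks $B_j\subset\Om$ of a common radius $\rho$, centered on $\eta((s,s'))$ and disjoint from the rest of $\eta$. Choose a point $x_j$ on the right of $\eta$, within $\rho/100$ of the center of $B_j$. Let $d_j=\dist(x_j,\eta)$ and $K_j=B(x_j,d_j/2)$. For large $n$, a walk from $K_j$ hits a pinned vertex before leaving $B(x_j,10d_j)$ with probability bounded below by a universal constant. By \eqref{eq:weight}, the excursions that visit some $K_j$ and stay in $B(x_j,10d_j)$ have total weight at least $ck$. We apply Lemma \ref{lem:pos} to the set of all free vertices in $\Om_n^+$, for which $h'=h$, with $t=k^{-1/4}$. With probability at least $1-Ck^{-1/4}$, the field is positive along one of these excursions.

We then have a positive path from $K_j$ to $\g_n$ inside $B_j$. Extend it from $K_j$ to the positive arc of $\Om_{S_n}$, by a curve whose image in $\D$ stays at a fixed distance from that of $\g_n$. The resulting curve separates in $\Om_n^+$ the points near $\eta(s)$ from the points near $\eta(s')$. But $\xi_n$ cannot meet its first part, because of the sign, nor its second part, because $\xi_n$ stays close to $\g_n$. So there is no such path $\xi_n$. We let $n\to\infty$, and then $k\to\infty$.
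\end{proof}

\subsection{SLE$_4$ forgets its domain near a point}

Let $f:\D\to\Om$ be conformal, with $f(0)=z$ and $f'(0)>0$. The \emph{shape} of $(\Om,a,b)$ seen from $z$ is the triple
$$\Big(\frac{f-z}{f'(0)},\ f^{-1}(a),\ f^{-1}(b)\Big).$$
It belongs to the Polish space $\mathcal X$ of normalized univalent maps on $\D$ (with locally uniform convergence) together with two distinct points of $\partial\D$. Shapes are not taken up to rotation, since the lattice is not rotation invariant.

\begin{lem}\label{lem:shape}
As $\e\to0$, the probability that $\crad_{\Om_t}(z)$ reaches $\e$ is equivalent to $\frac4\pi\e^{1/2}G_\Om(z)$. Conditionally on this event, the shape of $\Om_t$ seen from $z$ at that time converges in law in $\mathcal X$. The limit $\Pi$ does not depend on $(\Om,a,b,z)$.
\end{lem}

\begin{proof}
We use \eqref{eq:radial}, with $e^{-t}=\e/\crad_\Om(z)$. The transition density of $\Theta$ killed at $\{0,\pi\}$ satisfies $q_t(x,y)\sim\frac2\pi e^{-t/2}\sin x\sin y$, uniformly. This gives the first claim.

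For an integer $k\neq0$, let $q_t^k(x,y)$ be the kernel obtained by weighting paths by $e^{ik(V_t-V_0)}$. Under the law of a bridge from $x$ to $y$ in $(0,\pi)$, the variable $\int_0^1\cot\Theta_s\,ds$ is a nonconstant continuous function on a connected support. Hence $|q_1^k(x,y)|<q_1(x,y)$ everywhere. The operator with kernel $|q^k_1|$ is compact on $L^2(0,\pi)$, so its norm is attained, and is strictly less than the norm $e^{-1/2}$ of $q_1$. As $q_1$ is bounded, it follows that $q_t^k=o(e^{-t/2})$ uniformly.

Fix $T$, and condition on survival up to time $t$. By the Markov property at time $t-T$ and the above asymptotics, the pair formed by $e^{iV_{t-T}}$ and $(\Theta_{t-T+s})_{0\leq s\leq T}$ converges in law. In the limit, the first variable is uniform and independent of the second, whose law does not depend on the initial condition. So $(e^{iW},e^{iV})$ restricted to $[t-T,t]$ has a universal limit law.

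Finally, $f_t=f_{t-T}\circ\phi$, where $\phi:\D\to\D$ is univalent, $\phi(0)=0$, $\phi'(0)=e^{-T}$, and $\phi$ is a continuous function of $e^{iW}$ on $[t-T,t]$. By Koebe distortion, $(f_t-z)/f_t'(0)=e^T\phi+O(e^{-T})$ on compact subsets of $\D$, uniformly in $f_{t-T}$. We conclude by letting $t\to\infty$, and then $T\to\infty$.
\end{proof}

\subsection{Proof of the convergence of the expected length}

\begin{proof}[Proof of Proposition \ref{prop:exp}]
Fix $z\in\Om$ and a small $\e$. Let $\tau_n$ be the first step at which the conformal radius seen from $z$ is at most $100\e$, with $\tau_n=1$ if there is no such step. For large $n$, the curve does not visit $B(z,\e)$ before $\tau_n$. Along $\eta$, the conformal radius is continuous and strictly decreasing, and its terminal value has no atom. So $\tau_n$ converges almost surely to the corresponding time $\tau$, and $\mathbf 1_{\tau_n<1}\to\mathbf 1_{\tau<1}$. With $\nu_n=\Lambda/M(\d_n)$, we can write
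\begin{equation}\label{eq:fact}
\E_{S_n}[\nu_n(\theta_z^\e)]=\frac{\e^{1/2}p(\e/\d_n)}{p(1/\d_n)}\cdot\frac{\P(\tau_n<1)}{\e^{1/2}}\cdot\Phi_n^\e,
\qquad\Phi_n^\e=\frac{\E\big[\Lambda(\e^2\theta_z^\e)\,\big|\,\tau_n<1\big]}{M(\d_n/\e)}.
\end{equation}
By Proposition \ref{prop:edge}, the conditional expectation of $\Lambda(\e^2\theta_z^\e)/M(\d_n/\e)$ given $\g_n[0,\tau_n]$ is bounded by a universal constant for large $n$. Hence so is $\Phi_n^\e$.

Let $S_n'$ be another regular sequence with the same meshes and with limit $\Om'$. Let $z'\in\Om'$, and define $\Phi_n'^\e$ in the same way. We claim that
\begin{equation}\label{eq:claim}
\lim_{\e\to0}\limsup_{n\to\infty}|\Phi_n^\e-\Phi_n'^\e|=0.
\end{equation}
Call \emph{defect} of an explored domain seen from $z$ the Prokhorov distance between the law of $(h\circ f,f^{-1}\circ\g)$ and the level line coupling in $\D$ with the same marked points, where $f$ is normalized at $z$. Fix $\e$, condition on $\tau_n<1$, and consider the domain explored up to $\tau_n$. As $n\to\infty$, its defect tends to $0$ in probability by Lemma \ref{lem:stop}. Its conformal radius tends to $100\e$, and its shape converges in law to that of $\Om_\tau$ given $\tau<1$.

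Suppose that \eqref{eq:claim} fails. By Lemma \ref{lem:shape}, we can choose $\e_k\to0$, and then $n_k$ large, so that $|\Phi^{\e_k}_{n_k}-\Phi'^{\e_k}_{n_k}|\geq c$, $\d_{n_k}/\e_k\to0$, and the following holds for both random explored domains. The defect tends to $0$ and the conformal radius divided by $\e_k$ tends to $100$, both in probability, and the shape converges in law to $\Pi$. By Skorokhod's theorem, we can couple the two explored domains so that these convergences are almost sure, with the same limiting shape. Translate them by lattice vertices closest to $z$ and $z'$, and dilate them by $1/\e_k$. Almost surely, we get two regular sequences with meshes $\d_{n_k}/\e_k$ and with the same limit, which contains $B(0,25)$. The two test functions converge uniformly to $\theta$. Lemma \ref{lem:same}, \eqref{eq:one} and bounded convergence give $\Phi^{\e_k}_{n_k}-\Phi'^{\e_k}_{n_k}\to0$. This contradiction proves \eqref{eq:claim}.

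The first factor in \eqref{eq:fact} is the same for both sequences, and by \eqref{eq:sharp} its limsup is bounded uniformly in $\e$. By Lemma \ref{lem:shape}, the second factor tends to $\frac{40}\pi G_\Om(z)$ as $n\to\infty$ and then $\e\to0$. Therefore
$$\lim_{\e\to0}\limsup_{n\to\infty}\Big|G_{\Om'}(z')\,\E_{S_n}[\nu_n(\theta_z^\e)]-G_\Om(z)\,\E_{S_n'}[\nu_n(\theta_{z'}^\e)]\Big|=0.$$
We integrate against $\varphi(z)\tilde\varphi(z')$, where $\tilde\varphi\in C_c(\Om')$. The bound \eqref{eq:one} allows us to use dominated convergence, and to replace the mollified test functions by the original ones. We get
$$\E_{S_n}[\nu_n(\varphi)]\int\tilde\varphi\,G_{\Om'}-\E_{S_n'}[\nu_n(\tilde\varphi)]\int\varphi\,G_\Om\longrightarrow0.$$
Taking $S_n'=H_{\d_n}$ and $\tilde\varphi=\theta_0^{1/10}$, and recalling \eqref{eq:NM}, we obtain the first statement.

We apply it to the domains $t^{-1}H_{t\d}$, which have mesh $\d$, and to $\varphi(z)=\theta_0^{1/10}(tz)$. As $G_{H/t}(z)=t^{1/2}G_H(tz)$, this gives $N(t\d)/N(\d)\to t^{-2}\,t^{1/2}$.
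\end{proof}

\begin{rem}
The function $N$ is measurable and regularly varying, so that $N(\d)=\d^{-3/2+o(1)}$. By \eqref{eq:NM}, the two-arm probability satisfies $p(r)=r^{-1/2+o(1)}$.
\end{rem}

\section{Convergence of the length}\label{sec:conv}

We now work in the setup of Theorem \ref{thm:main}, along a sequence $\d_n\to0$. By Rad\'o's theorem, the uniformizing maps of the domains converge uniformly on $\overline\D$. By Theorem \ref{thm:SS}, we can thus assume that, almost surely, $h_n\to h$ and $\g_n\to\eta$ uniformly on $[0,1]$. Let $\mu_n=\Lambda/N(\d_n)$. Fix a nonnegative $\varphi\in C_c(D)$, and let
$$A_n(s)=\int_{\g_n[0,s]}\varphi\,d\mu_n,\qquad A(s)=\int_{\eta[0,s]}\varphi\,d\mu.$$
By \eqref{eq:NM}, the bounds of Proposition \ref{prop:mom} hold for $\mu_n$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that $A_n\to A$ uniformly, in probability. Fix $\rho>0$, and let $\sigma^0=0$. Let $\sigma^{k+1}$ be the first time after $\sigma^k$ at which $\eta$ is at distance $\rho_k$ from $\eta(\sigma^k)$, or $1$ if there is none. A continuous function has only countably many local maximum values. So we can choose deterministic radii $\rho_k\in[\rho,2\rho]$, by induction, such that almost surely $\rho_k$ is not a local maximum value of this distance. The analogous stopping times $\sigma_n^k$ of $\g_n$ then converge almost surely to $\sigma^k$.

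Let $Z_n^k=\E[A_n(1)-A_n(\sigma_n^k)\mid\g_n[0,\sigma_n^k]]$, and define $Z^k$ in the same way for $\eta$. We will see in Lemma \ref{lem:pot} that $Z_n^k\to Z^k$ in $L^1$. Consider the increments $X_n^k=A_n(\sigma_n^{k+1})-A_n(\sigma_n^k)$, and their analogues $X^k$. By Lemma \ref{lem:stop}, we have in $L^1$
$$\E\big[X_n^k\,\big|\,\g_n[0,\sigma_n^k]\big]=Z_n^k-\E\big[Z_n^{k+1}\,\big|\,\g_n[0,\sigma_n^k]\big]\longrightarrow\E\big[X^k\,\big|\,\eta[0,\sigma^k]\big].$$
In other words, the compensator of the sequence $(A_n(\sigma_n^k))_k$ converges, for each $k$, to that of $(A(\sigma^k))_k$.

Each of these sequences differs from its compensator by a martingale. By Doob's inequality, the suprema of these martingales have second moments at most $4\E\sum_k(X_n^k)^2$ and $4\E\sum_k(X^k)^2$. The pieces of curves have diameter at most $5\rho$ for large $n$. So \eqref{eq:two} gives $\limsup_n\E\sum_k(X_n^k)^2\leq C\rho^{1/2}$. Similarly, $\E\sum_k(X^k)^2\to0$ as $\rho\to0$ by dominated convergence, since $\mu$ has no atoms and $\mu(\varphi)\in L^2$. These sums also control the largest increments. Almost surely, $\sigma^k=1$ for some $k$, and then $\sigma_n^{k+1}=1$ for large $n$. As $A_n$ and $A$ are nondecreasing and $A$ is continuous, letting $n\to\infty$ and then $\rho\to0$ gives $\sup|A_n-A|\to0$ in probability.

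We next remove the test function. Fix $\alpha\in(1/2,\beta)$. By Proposition \ref{prop:edge} and \eqref{eq:potter}, an edge at distance $d\leq1$ from $\partial D_{\d_n}$ is on $\g_n$ with probability at most $C(d+\d_n)^{-\alpha}p(1/\d_n)$. Summing over dyadic layers with \eqref{eq:bdry}, we get for $t\leq1$
$$\E\big[\mu_n\{z:\dist(z,\partial D_{\d_n})\leq t\}\big]\leq C(t+\d_n)^{\beta-\alpha}.$$
Together with Proposition \ref{prop:exp}, this shows that $G_D$ is integrable and that $\E|\g_n|/N(\d_n)\to\int_DG_D$. In particular, $\mu(D)<\infty$. Letting $\varphi$ increase to $1$, we also find that
$$\sup_{s\in[0,1]}\big|\mu_n(\g_n[0,s])-\mu(\eta[0,s])\big|\longrightarrow0\qquad\text{in probability}.$$
Up to one step, the first term is the number of steps before $s$, divided by $N(\d_n)$. The second is continuous and strictly increasing in $s$ (Proposition \ref{prop:LR}). Hence their inverses, extended by the value $1$, converge uniformly on $[0,\infty)$ in probability. Composing with $\g_n\to\eta$ gives $\hat\g_{\d_n}\to\hat\eta$.
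\end{proof}

\begin{lem}\label{lem:pot}
Let $\sigma_n$ and $\sigma$ be stopping times of $\g_n$ and $\eta$, with $\sigma_n\to\sigma$ almost surely. Then
$$\E\big[A_n(1)-A_n(\sigma_n)\,\big|\,\g_n[0,\sigma_n]\big]\longrightarrow\E\big[A(1)-A(\sigma)\,\big|\,\eta[0,\sigma]\big]\qquad\text{in }L^1.$$
\end{lem}

\begin{proof}
The function $\varphi$ need not have compact support in the slit domain, so we cut it off. Let $\chi$ be continuous and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $t>0$, set $\varphi_n^t=\varphi\cdot\chi(\dist(\cdot,\g_n[0,\sigma_n])/t)$, and define $\varphi^t$ in the same way from $\eta[0,\sigma]$. Let $\mu_n'$ and $\mu'$ be the parts of $\mu_n$ and $\mu$ that come after the stopping times. All the masses below are dominated by $A_n(1)$ or $A(1)$, which are bounded in $L^2$. It is thus enough to prove convergences in probability.

The functions $\varphi_n^t$ converge uniformly to $\varphi^t$, and their supports eventually lie in a fixed compact subset of $D_\sigma$. On $\{\sigma<1\}$, Lemma \ref{lem:stop} and Propositions \ref{prop:exp} and \ref{prop:LR} give
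$$\E\big[\mu_n'(\varphi_n^t)\,\big|\,\g_n[0,\sigma_n]\big]\longrightarrow\int\varphi^tG_{D_\sigma}=\E\big[\mu'(\varphi^t)\,\big|\,\eta[0,\sigma]\big]$$
in probability. On $\{\sigma=1\}$, we have $\mu'_n(\varphi_n^t)=0$ for large $n$. The indicator of this event is a limit in probability of functions of $\g_n[0,\sigma_n]$, so the left side tends to $0$ there, and the convergence still holds.

It remains to bound the errors. As $t\to0$, $\mu'(\varphi-\varphi^t)\to0$ by monotone convergence. Now fix $\rho>0$. As $\eta$ is simple, with probability tending to $1$ as $n\to\infty$ and then $t\to0$, the points of $\g_n[\sigma_n,1]$ within distance $2t$ of $\g_n[0,\sigma_n]$ all lie in $B(\eta(\sigma),\rho)$. By \eqref{eq:two}, the largest mass given by $\varphi\,d\mu_n$ to a ball of radius $\rho$ has second moment at most $C(\rho+\d_n)^{1/2}$. As $\rho$ is arbitrary, $\lim_{t\to0}\limsup_n\E[\mu_n'(\varphi-\varphi_n^t)]=0$.
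\end{proof}

\section{Other normalizations and boundary values}\label{sec:other}

We expect that $\d^{3/2}N(\d)$ converges to a positive constant. Our argument compares scales whose ratio is fixed before the mesh tends to $0$, so it cannot exclude a slowly varying correction. Doing so would presumably require a rate in the height gap lemma of \cite{SS09}.

One could also consider other constant boundary values, for which the contour line converges to an SLE$_4(\rho_1;\rho_2)$ process \cite{SS09}, or other periodic triangulations. Sections \ref{sec:cond} and \ref{sec:arm} use the precise value of $\lambda$ only through Theorem \ref{thm:SS}, but Lemma \ref{lem:shape} would have to be adapted to take force points into account. We have not carried out these extensions.

\end{document}
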